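\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Domains of attraction of the totally asymmetric simple exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The extremal invariant measures of the totally asymmetric simple exclusion process (TASEP) on $\Z$ have been known since 1976: they are the Bernoulli measures and the blocking measures. Convergence to one of them has been established only for special classes of initial laws, such as product measures and configurations with an asymptotic density.

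In this paper, we determine the domain of attraction of every extremal invariant measure. The condition is necessary and sufficient, applies to arbitrary initial laws, and is given by an explicit series of covering numbers computed from the initial height function. The main ingredient is a Wiener-type test for exponential last passage percolation on an arbitrary down-right set, uniform in the aspect ratio. For a standing shock, the test gives a sharp threshold of order $L^{1/3}$ when one side is regular. It also shows that a deterministic advantage of order $t^{1/3}(\log t)^{2/3}$ for one side can be overturned by the entropy of the other.
\end{abstract}

\section{Introduction}

\subsection{Background}

The exclusion process \cite{Spi70} is one of the basic interacting particle systems. Its ergodic theory consists of two problems. The first is to find the extremal invariant measures. The second is to find the domain of attraction of each of them, that is, the set of initial laws $\mu$ for which the law $\mu S(t)$ at time $t$ converges weakly to it. For symmetric jump rates both problems were solved by Liggett and Spitzer in the 1970s; see \cite[Section VIII.1]{Lig85}. On $\Z$, for example, $\mu S(t)$ converges to the Bernoulli product measure $\nu_\rho$ if and only if $\sum_y p_t(x,y)\eta(y)\to\rho$ in $\mu$-probability for every $x$, where $p_t$ is the kernel of a single particle.

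In TASEP on $\Z$, each particle jumps one step to the right at rate one, provided the target site is empty. The first problem was solved by Liggett \cite{Lig76}. The extremal invariant measures are $\nu_\rho$, $0\le\rho\le1$, and the point masses on the translates of the blocking configuration $\zeta=\mathbf 1_{\{x\geq 1\}}$.

The second problem has remained open; see the discussion in \cite[Section 1]{Jun03}. Liggett \cite{Lig75,Lig77} found the limit for product measures with densities $\rho_-$ at $-\infty$ and $\rho_+$ at $+\infty$, except when $\rho_-=1-\rho_+<1/2$. Rost \cite{Ros81} proved local equilibrium for the step initial condition. Mountford \cite{Mou01} treated translation ergodic initial laws, and Bahadoran and Mountford \cite{BM06} treated configurations having a density.

The excluded case is the standing shock, where the densities do not determine the limit. Product initial laws can lead to the mixture $\frac12(\nu_{\rho_-}+\nu_{\rho_+})$ \cite{ABL88}, and there are initial conditions with no limit \cite{Lig75}. Shock fluctuations are known for particular initial conditions \cite{FF94,FN15,FGN19}. The sufficient conditions for convergence of the KPZ equation \cite{JRS22} and the KPZ fixed point \cite{BSS24} exclude the same case. For the KPZ equation, Dunlap and Sorensen \cite{DS24} showed that the time-averaged limits are then mixtures, and left open how they depend on the initial data. The scaling limit of TASEP \cite{MQR21} does not decide the question either, since the relevant part of an arbitrary configuration may be much longer than $t^{2/3}$.

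In this paper, we solve the second problem for TASEP, with no assumption on the initial law.

\subsection{Main results}

Let $\N=\{1,2,\ldots\}$ and $s_\pm=\max(\pm s,0)$. For $z=(a,b)\in(0,\infty)^2$ and $m\in\N$, put
\[
k(z)=a\wedge b,\quad g(z)=(\sqrt a+\sqrt b)^2,\quad \sigma(z)=\frac{g(z)^{2/3}}{(ab)^{1/6}},\quad s_t(z)=\frac{t-g(z)}{\sigma(z)},\quad r_m=\Big(\frac{3m}{4}\Big)^{2/3}.
\]
We call $\cD\subset\Z^2$ \emph{down-right} if it contains no points $(a,b)$, $(a',b')$ with $a<a'$ and $b<b'$.

\begin{defn}[The entropy series]
For a down-right set $\cD$ and $t>0$, let $N_m$ be the number of distinct values of $\lfloor (m^2k(z))^{1/3}\rfloor$ among the points $z\in\cD\cap\N^2$ with $s_t(z)\le r_m$. Define
\begin{equation}\label{eq:W}
W_t(\cD)=\sup_{z\in\cD\cap\N^2}s_t(z)_-+\sum_{m\ge1}\frac{\e^{-m}}{m}N_m\in[0,\infty],
\end{equation}
where an empty supremum is $0$.
\end{defn}

The height function of $\eta\in\{0,1\}^\Z$ is defined by $h(0)=0$ and $h(y-1)-h(y)=\eta(y)$. For $n\in\Z$ and $A\subset\Z$, let
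\[
z_n(y)=\big(n-h(y),\,n-h(y)-y\big),\qquad \cD_n(A)=\{z_n(y):y\in A\},\qquad W_t(A,n)=W_t(\cD_n(A)).
\]
The set $\cD_n(A)$ is down-right. Finally, let $\rho_t(y)$ be the point of $[0,1]$ nearest to $(1+y/t)/2$, and let
\[
A_t(\rho,\eps)=\{y\in\Z:|\rho_t(y)-\rho|<\eps\}.
\]

\begin{thm}\label{thm:main}
Let $\mu$ be any probability measure on $\{0,1\}^\Z$.
\begin{enumerate}
\item[(a)] Let $\rho\in[0,1]$. Then $\mu S(t)\to\nu_\rho$ if and only if, for every $\eps>0$,
\begin{equation}\label{eq:testa}
\inf_{n\in\Z}\left\{\frac1{W_t(A_t(\rho,\eps),n)}+W_t\big(A_t(\rho,\eps)^c,\,n+\lceil1/\eps\rceil\big)\right\}\longrightarrow0
\end{equation}
in $\mu$-probability as $t\to\infty$.
\item[(b)] We have $\mu S(t)\to\delta_\zeta$ if and only if, for every $\eps>0$,
\begin{equation}\label{eq:testb}
\inf_{n\in\Z}\left\{W_t(\Z,n)+\frac1{W_t(A_t(0,\eps),n+1)}+\frac1{W_t(A_t(1,\eps),n+1)}\right\}\longrightarrow0
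\end{equation}
in $\mu$-probability as $t\to\infty$.
\end{enumerate}
\end{thm}

The other blocking measures are obtained by translating $\mu$, so the theorem covers all extremal invariant measures. As in the symmetric case, the condition involves only an explicit function of the initial configuration. Informally, $W_t(A,n)$ measures how likely the sites of $A$ are to hold the current through the origin below $n$.

We illustrate the test at the standing shock. Fix $0<\rho<1/2$ and a deterministic $\eta$. Write $\eta(I)$ for the number of particles in $I$, and for $L\ge0$ put
\[
D(-L)=\eta((-L,0])-\rho L,\qquad D(L)=(1-\rho)L-\eta((0,L]).
\]

\begin{cor}\label{cor:regular}
Suppose $D(-L)=O(L^{1/3})$. Then $\delta_\eta S(t)\to\nu_\rho$ if and only if $D(L)/L^{1/3}\to+\infty$ as $L\to\infty$.
\end{cor}

Without regularity, one might try to compare the two sides through their Hopf--Lax values
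\[
U^\pm(t)=\min_{0\le L\le t}\Big\{D(\pm L)+\frac{(L-vt)^2}{4t}\Big\},\qquad v=1-2\rho,
\]
and expect that $U^+-U^-\gg t^{1/3}$ suffices. This is false, and the series in \eqref{eq:W} is the reason.

\begin{cor}\label{cor:log}
There are $c_1,C_1>0$, depending only on $\rho$, with the following properties.
\begin{enumerate}
\item[(a)] If $D(y)=o(|y|)$ and $U^+(t)-U^-(t)\ge C_1t^{1/3}(\log t)^{2/3}$ for all large $t$, then $\delta_\eta S(t)\to\nu_\rho$.
\item[(b)] There is $\eta$ with $D(y)=o(|y|)$ and $U^+(t)-U^-(t)\ge c_1t^{1/3}(\log t)^{2/3}$ for all large $t$, such that $\delta_\eta S(t)$ does not converge to $\nu_\rho$.
\end{enumerate}
\end{cor}

\subsection{Outline of the proof and some discussions}

By Sepp\"al\"ainen's envelope formula \cite{Sep99}, the current through the origin is a minimum over starting sites $y$. Convergence to $\nu_\rho$ is equivalent to all near-minimizers having $\rho_t(y)\approx\rho$. The comparison behind this equivalence is of a standard type; see, for example, \cite{JRS22,BSS24}.

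After time reversal, the initial condition becomes a set to be hit by a Markov chain, namely the chain of RSK shapes along a down-right path. The main step is Theorem \ref{thm:hit}, which says that the hitting probability tends to $0$ or to $1$ exactly when $W_t$ tends to $0$ or to $\infty$. The upper bound extends a last passage path to a common endpoint. The lower bound is a second moment estimate, for which we diagonalize the chain with multivariate Laguerre polynomials. The same diagonalization shows that two distant parts of the initial condition cannot be coupled so that one always wins, unless a deterministic level separates them. This gives the necessity of the test.

Estimates of extreme-value probabilities by covering numbers go back to Pickands \cite{Pic69}. A test of the same form was proved by Khoshnevisan, Levin and M\'endez-Hern\'andez \cite{KLM} for the Ornstein--Uhlenbeck process on Wiener space. For maxima of Airy processes over intervals, see \cite{FV21,CP26}. Here the set and the threshold profile are arbitrary, and $k(z)$ may be of any order between $1$ and $t$. This last uniformity is needed for $\nu_0$, $\nu_1$ and $\delta_\zeta$.

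The proof uses the exact structure of TASEP. We do not treat the partially asymmetric process, and we do not characterize convergence to non-extremal invariant measures.

\subsection*{Notation and conventions}
The letters $c,C$ denote positive constants that may change from line to line. They are universal unless a dependence is indicated or the relevant parameters have been fixed. We write $f\asymp f'$ if $cf'\le f\le Cf'$. We often use that, for $z\in\N^2$,
\[
g(z)\asymp a\vee b,\qquad \sigma(z)\asymp k(z)^{-1/6}\sqrt{g(z)}.
\]
The function $W_t$ is increasing and subadditive in the set.

\subsection*{Organization of the paper}
Section \ref{sec:lpp} states the hitting estimates and diagonalizes the RSK chain. Section \ref{sec:one} contains the one-point bounds, and Section \ref{sec:hit} proves the hitting estimates. Theorem \ref{thm:main} is proved in Section \ref{sec:tasep}, and the corollaries in Section \ref{sec:shock}.

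\section{Hitting estimates for last passage percolation}\label{sec:lpp}

\subsection{Statements}

Attach independent exponential weights of mean one to the sites of $\N^2$. Let $G(z)$ be the maximal weight of an up-right path from $(1,1)$ to $z$, and let $G=0$ outside $\N^2$. Put
\[
\cE_t(\cD)=\{G(z)>t\text{ for some }z\in\cD\}.
\]
In the next two statements, $t\to\infty$ along an arbitrary sequence, and $\cD,\cD'$ are down-right sets that vary arbitrarily along the sequence. The proofs are deferred to Section \ref{sec:hit}.

\begin{thm}\label{thm:hit}
We have $\PP(\cE_t(\cD))\to0$ if and only if $W_t(\cD)\to0$, and $\PP(\cE_t(\cD))\to1$ if and only if $W_t(\cD)\to\infty$.
\end{thm}

\begin{prop}\label{prop:mix}
Fix $\eps>0$. Suppose that $(a'-b')-(a-b)\ge\eps t$ for all $(a,b)\in\cD$ and $(a',b')\in\cD'$, or that the same holds with $\cD$ and $\cD'$ exchanged. If $\PP(\cE_t(\cD)\setminus\cE_t(\cD'))\to0$, then
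\[
\PP(\cE_t(\cD))\,\PP(\cE_t(\cD')^c)\to0.
\]
\end{prop}

\subsection{The RSK chain along a down-right path}

For $z=(a,b)\in\N^2$, let $\Lambda(z)$ be the RSK shape of the weights in $[1,a]\times[1,b]$. It consists of $k(z)$ positive numbers. The sum of the $i$ largest is the maximal weight of $i$ disjoint up-right paths, so the largest is $G(z)$. Write $|\Lambda|$ for the sum of all entries. Shapes on the axes are empty.

Fix a lattice path with steps $(1,0)$ and $(0,-1)$ from the vertical to the horizontal axis. RSK is a bijection between fillings of the diagram under the path by nonnegative integers and sequences of partitions along the path in which neighbours interlace \cite[Section 4]{Kra06}, \cite[Section 2.2]{BCGR22}. The sum of the filling is the sum of the increments of $|\Lambda|$ over the horizontal steps. Apply this to geometric weights and pass to the exponential limit. The joint density of the shapes along the path is then the product of the interlacing indicators and of the factors $\exp(|\Lambda(z)|-|\Lambda(z+(1,0))|)$ over the horizontal steps. In particular, the shapes form a Markov chain along the path.

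Let $\Delta$ be the Vandermonde product. The Gelfand--Tsetlin patterns with $N$ rows whose top row is $x\in(0,\infty)^k$, padded with zeros, have volume proportional to $\Delta(x)\prod x_l^{N-k}$. This gives the following known marginals \cite{Joh00,FR05}. Let $k\le b$, $\alpha=b-k$ and $x=\Lambda(k,b)$. Up to constants, the densities of $x$, of $(x,y)$ with $y=\Lambda(k,b+1)$, and, for $\alpha\ge1$, of $(x,y)$ with $y=\Lambda(k+1,b)$ are
\begin{align}
&\Delta(x)^2\prod_{l=1}^k x_l^\alpha\e^{-x_l},\label{eq:lue}\\
&\Delta(x)\Delta(y)\prod_{l=1}^k x_l^\alpha\e^{-y_l}\ \mathbf 1\{0<x_1<y_1<\cdots<x_k<y_k\},\label{eq:stepA}\\
&\Delta(x)\Delta(y)\prod_{l=0}^k y_l^{\alpha-1}\e^{-y_l}\ \mathbf 1\{0<y_0<x_1<\cdots<x_k<y_k\}.\label{eq:stepB}
\end{align}
The case $a>b$ follows by transposition.

Let $\pi_n^\alpha$ be the monic Laguerre polynomials, with squared norms $n!(n+\alpha)!$. Let $\varphi_n^\alpha$ be the corresponding orthonormal functions in $L^2(0,\infty)$. For a partition $\lambda$, write $(a)_\lambda=\prod_q(a+q)$, where $q$ runs over the contents (column minus row) of the boxes of $\lambda$. If $z=(a,b)$, $k=k(z)$, $\alpha=|a-b|$ and $\lambda$ has at most $k$ rows, define
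\[
P_\lambda^z=\frac{\det[\pi^\alpha_{\lambda_i+k-i}(x_l)]_{i,l=1}^k}{\det[\pi^\alpha_{k-i}(x_l)]_{i,l=1}^k}\quad\text{at }x=\Lambda(z),\qquad F_\lambda^z=\frac{P_\lambda^z}{\sqrt{(a)_\lambda(b)_\lambda}}.
\]
Put $F^z_\lambda=0$ if $\lambda$ has more than $k$ rows. By \eqref{eq:lue} and Andr\'eief's identity, the nonzero $F_\lambda^z$ form an orthonormal basis of the square integrable functions of $\Lambda(z)$. These are the multivariate Laguerre polynomials \cite{BF97}. Their behaviour under interlacing kernels is known, see for example \cite{KS25}, and we include the short computation that we need.

\begin{lm}\label{lm:diag}
Let $z=(a,b)$ and $z'=(a',b')$ be points of $\N^2$ with $a\le a'$ and $b\ge b'$. Then $\EE[F_\lambda^z\mid\Lambda(z')]=w_\lambda F_\lambda^{z'}$, where
\begin{equation}\label{eq:w}
w_\lambda=\left(\frac{(a)_\lambda(b')_\lambda}{(a')_\lambda(b)_\lambda}\right)^{1/2}
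\end{equation}
if $\lambda$ has at most $a\wedge b'$ rows, and $w_\lambda=0$ otherwise.
\end{lm}

\begin{proof}
Put $n_i=\lambda_i+k-i$. In \eqref{eq:stepA}, integrate the two determinants defining $P_\lambda^{(k,b)}$ column by column, using $(x^{\alpha+1}\pi_n^{\alpha+1})'=(n+\alpha+1)x^\alpha\pi_n^\alpha$. This gives
\[
\EE[P_\lambda^{(k,b)}\mid\Lambda(k,b+1)]=\prod_{i=1}^k\frac{k-i+\alpha+1}{n_i+\alpha+1}\,P_\lambda^{(k,b+1)}=\frac{(b)_\lambda}{(b+1)_\lambda}P_\lambda^{(k,b+1)}.
\]
In \eqref{eq:stepB}, use $(\pi_{n+1}^{\alpha-1})'=(n+1)\pi_n^\alpha$. The resulting determinant of differences is a determinant of size $k+1$ with an extra row of ones. Hence
\[
\EE[P_\lambda^{(k,b)}\mid\Lambda(k+1,b)]=\prod_{i=1}^k\frac{k-i+1}{n_i+1}\,P_\lambda^{(k+1,b)}=\frac{(k)_\lambda}{(k+1)_\lambda}P_\lambda^{(k+1,b)}.
\]
So a step that increases one coordinate from $\ell$ to $\ell+1$ multiplies $F_\lambda$ by $((\ell)_\lambda/(\ell+1)_\lambda)^{1/2}$. The reverse step is the adjoint operator. It has the same multiplier, and it annihilates the $F_\lambda$ that have too many rows. Now apply the Markov property along the path from $z$ down to $(a,b')$ and then right to $z'$.
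\end{proof}

\subsection{Covariances of counting variables}

Fix $z\in\N^2$ and $x>0$, with $k,\alpha$ as above. Let $X$ be the number of entries of $\Lambda(z)$ above $x$. For $i,j\ge-k$ put
\[
A_{ij}=\int_x^\infty\varphi^\alpha_{k+i}\varphi^\alpha_{k+j},\qquad q_j=A_{jj},\qquad p=\EE X=\sum_{-k\le i<0}q_i.
\]
The Cauchy--Schwarz and Bessel inequalities give
\begin{equation}\label{eq:bessel}
A_{ij}^2\le q_iq_j,\qquad \sum_jA_{ij}^2\le q_i.
\end{equation}
Define
\[
Q(\delta)=\sum_{-k\le i<0\le j}\e^{-\delta(|i|+j\wedge k)/4}A_{ij}^2,\qquad \delta(z,z')=\max\Big(\frac{|a-a'|}{a\vee a'},\frac{|b-b'|}{b\vee b'}\Big).
\]
Note that $\delta(z,z')\ge|k(z)-k(z')|/(k(z)\vee k(z'))$.

\begin{lm}\label{lm:cov}
Let $z,z'$ be as in Lemma \ref{lm:diag}, and let $\delta=\delta(z,z')$. Let $X',Q'$ be defined from $z'$ and any threshold $x'>0$. Then
\[
\Var\big(\EE[X\mid\Lambda(z')]\big)\le Q(\delta),\qquad |\Cov(X,X')|\le\sqrt{Q(\delta)Q'(\delta)}.
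\]
\end{lm}

\begin{proof}
Multiplying $\det[\varphi^\alpha_{k+i}(x_l)]_{-k\le i<0,\,1\le l\le k}$ by $X$ gives the sum of the $k$ determinants in which one row is multiplied by $\mathbf 1_{(x,\infty)}$. Expand that row in the basis $(\varphi_n^\alpha)$. We obtain
\[
X-p=\sum_{-k\le i<0\le j}\pm A_{ij}F^z_{\lambda(i,j)},
\]
where $\lambda(i,j)$ is the hook with contents $i+1,\ldots,j$.

In \eqref{eq:w}, a box of content $q$ contributes the factor $\frac{(a+q)(b'+q)}{(a'+q)(b+q)}\le1$ to $w_\lambda^2$. If $q\le k(z)$ or $q\le k(z')$, then $q\le a'\wedge b$, and this factor is at most $1-\delta/2$. Therefore $w_{\lambda(i,j)}\le\e^{-\delta(|i|+j\wedge k)/4}$, both for $k=k(z)$ and for $k=k(z')$. The two claims follow from Lemma \ref{lm:diag} and the Cauchy--Schwarz inequality.
\end{proof}

\section{One-point estimates}\label{sec:one}

\begin{lm}\label{lm:tight}
\begin{enumerate}
\item[(a)] As $T\to\infty$, $\sup_{z\in\N^2}\PP(|G(z)-g(z)|>T\sigma(z))\to0$.
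\item[(b)] For every $S>0$ there is $c_S>0$ such that $c_S\le\PP(G(z)>g(z)+s\sigma(z))\le1-c_S$ whenever $|s|\le S$ and $g(z)$ is large enough, depending on $S$.
\end{enumerate}
\end{lm}

\begin{proof}
Any sequence with $g(z)\to\infty$ has a subsequence on which $k(z)\to\infty$ or $k(z)$ is constant. In the first case $(G-g)/\sigma$ converges to the GUE Tracy--Widom law, whatever the aspect ratio, by \eqref{eq:lue} and \cite[Theorem 1.4]{RRV11}. In the second case it converges to an affine image of the largest eigenvalue of a $k\times k$ GUE matrix \cite{Bar01}. These limit laws are continuous and have full support. Both statements follow by compactness.
\end{proof}

We also need upper tails up to constant factors. We start with a single Laguerre function.

\begin{lm}\label{lm:laguerre}
There is a constant $s_*\geq1$ such that the following holds. Let $1\le n\le\beta$ be integers, $x>0$, $s=s_x(n,\beta)$ and $q=\int_x^\infty(\varphi_n^{\beta-n})^2$. Then
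\begin{align}
q&\le Cn^{-1/3}\e^{-cs_++Cs_-},\label{eq:qcrude}\\
q&\asymp n^{-1/3}s^{-1}\e^{-\frac43s^{3/2}}\qquad\text{if }s_*\le s\le n^{1/5}.\label{eq:qsharp}
\end{align}
\end{lm}

\begin{proof}
Write $g,\sigma$ for the values at $(n,\beta)$, and $\varphi=\varphi_n^{\beta-n}$. The Laguerre polynomial $L_n^{\beta-n}(x)$ is the coefficient of $u^n$ in $(1+u)^\beta\e^{-xu}$. Hence, for any $R\in(0,1)$,
\begin{equation}\label{eq:contour}
\varphi(x)^2=\frac{n!}{\beta!}x^{\beta-n}\e^{-x}\Big|\frac1{2\pi}\int_{-\pi}^\pi\e^{\Phi(R\e^{\mathrm i\theta})}\,\mathrm d\theta\Big|^2,\qquad \Phi(u)=\beta\log(1-u)+xu-n\log u.
\end{equation}
The inequality $\log(1+w)\le w$ gives
\begin{equation}\label{eq:descent}
\operatorname{Re}\Phi(R\e^{\mathrm i\theta})\le\Phi(R)-(1-\cos\theta)V,\qquad V=xR-\frac{\beta R}{(1-R)^2}.
\end{equation}

\emph{The saddle point.} For $x>g$, let $B=\big((x-g)(x-(\sqrt\beta-\sqrt n)^2)\big)^{1/2}$, and take $R=2n/(x+n-\beta+B)$. This is the smaller root of $\Phi'$. It decreases in $x$, and $R\le\sqrt{n/g}\le1/2$. At this point
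\[
V=R^2\Phi''(R)=n-\frac{\beta R^2}{(1-R)^2}=\frac{RB}{1-R},
\]
and $V$ increases in $x$. Define $I(x)$ by $\e^{-I}=n^n\beta^{-\beta}\e^{\beta-n}x^{\beta-n}\e^{-x+2\Phi(R)}$. Direct substitution gives $I(g)=0$ and $I'=B/x$, and $I'$ is increasing. For $0<s\le2n^{2/3}$ we get
\begin{equation}\label{eq:saddle}
R\asymp\sqrt{n/\beta},\qquad V\asymp n^{2/3}\sqrt s,\qquad\sigma I'\asymp\sqrt s,\qquad I=\tfrac43s^{3/2}+O(s^{5/2}n^{-2/3}).
\end{equation}

By \eqref{eq:contour}, \eqref{eq:descent} and Stirling's formula,
\begin{equation}\label{eq:phi}
\varphi(x)^2\le C\sqrt{n/\beta}\;V^{-1}\e^{-I(x)},\qquad x>g.
\end{equation}
Since $V$ and $I'$ increase, $q\le C\sqrt{n/\beta}\,\e^{-I}/(VI')$. With \eqref{eq:saddle}, this proves the upper bound in \eqref{eq:qsharp}. Bounding $V$ and $I'$ below by their values at $s=1$ proves \eqref{eq:qcrude} for $s\ge1$.

\emph{The lower bound.} On $|u|=R$,
\[
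|(u\partial_u)^3\Phi|=\Big|xu-\frac{\beta u(1+u)}{(1-u)^3}\Big|\le(x-\beta)R+C\beta R^2\le Cn,
\]
because $(x-\beta)R=n+\beta R^2/(1-R)$. Thus $\Phi(R\e^{\mathrm i\theta})-\Phi(R)=-V\theta^2/2+O(n|\theta|^3)$. Together with \eqref{eq:descent}, this yields
\[
\int_{-\pi}^\pi\e^{\Phi(R\e^{\mathrm i\theta})-\Phi(R)}\,\mathrm d\theta=\int_{-\pi}^\pi\e^{-V\theta^2/2}\,\mathrm d\theta+O(nV^{-2}).
\]
The error is $O(s^{-3/4}V^{-1/2})$. So \eqref{eq:phi} is sharp up to a constant for $s_*\le s\le2n^{2/3}$, if $s_*$ is large. Integrating over $[x,x+\sigma s^{-1/2}]$ gives the lower bound in \eqref{eq:qsharp}.

\emph{The case $s<1$.} Keep $R$ at its value for $x_1=g+\sigma$. Passing from $x_1$ to $x$ lowers $V$ by $(x_1-x)R\le C(1-s)n^{1/3}$. Hence $V\ge cn^{2/3}$ as long as $1-s\le c'n^{1/3}$, for a small constant $c'$. For this fixed $R$, the logarithmic derivative of $x^{\beta-n}\e^{-x+2\Phi(R)}$ on $(0,x_1]$ is at least $-I'(x_1)\ge-C/\sigma$. Therefore $\varphi(x)^2\le C\sigma^{-1}n^{-1/3}\e^{C(1-s)}$ in this range, and integration gives \eqref{eq:qcrude}. If $1-s>c'n^{1/3}$, then \eqref{eq:qcrude} follows from $q\le1$.
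\end{proof}

Return to the quantities $q_j$ and $p$ of Section \ref{sec:lpp}, and put $\kappa=(ab/g(z))^{1/3}\asymp k^{1/3}$.

\begin{lm}\label{lm:tail}
Let $s=s_x(z)\geq0$. Then
\begin{equation}\label{eq:pcrude}
\PP(G(z)>x)\le p\le C\e^{-c\sqrt s}.
\end{equation}
There is a constant $s_0$ such that, if $s_0\le s\le k^{1/12}$, then
\begin{align}
p&\asymp s^{-3/2}\e^{-\frac43s^{3/2}},\label{eq:psharp}\\
q_j&\le C\sqrt s\,p/\kappa\qquad\qquad\ \text{for }-k\le j\le\kappa/\sqrt s,\label{eq:qnear}\\
q_j&\le C\kappa^{-1}\e^{-cs+Cj/\kappa}\qquad\text{for }0\le j\le k.\label{eq:qfar}
\end{align}
\end{lm}

\begin{proof}
Assume $z=(k,b)$ with $k\le b$. For $j>-k$, Lemma \ref{lm:laguerre} applies to $q_j$ with the parameter $s^{(j)}=s_x(k+j,b+j)$. The function $j\mapsto g(k+j,b+j)$ is concave, with slope $\sigma(z)/\kappa$ at $0$. Hence
\[
s^{(j)}\ge\frac{\sigma(z)}{\sigma(k+j,b+j)}\,(s-j/\kappa).
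\]
The ratio is $\asymp1$ for $-k/2\le j\le k$, and it is at least $ck^{-1/6}$ for $-k<j<-k/2$. So \eqref{eq:qcrude} gives \eqref{eq:qfar}, as well as
\begin{equation}\label{eq:qneg}
q_j\le C\kappa^{-1}\e^{-c(s+|j|/\kappa)}\quad(-k/2\le j<0),\qquad q_j\le C\e^{-c(sk^{-1/6}+\sqrt k)}\quad(-k\le j<-k/2).
\end{equation}
The index $j=-k$ needs a separate argument. There $(\varphi_0^\alpha)^2$ is a Gamma density with mean $\alpha+1\le b$, and $x-\alpha-1\ge s\sigma(z)+2\sqrt{kb}$. The exponential Markov inequality with parameter $1/(2\sqrt b)$ gives the stated bound. Summing \eqref{eq:qneg} and using $sk^{-1/6}+\sqrt k\ge2\sqrt s$ proves \eqref{eq:pcrude}.

Now let $s_0\le s\le k^{1/12}$, with $s_0$ large, so that $k$ is large too. For $|j|\le\sqrt k$, Taylor's formula gives $s^{(j)}=s-j/\kappa+O(k^{-1/3})$. By \eqref{eq:qsharp},
\[
q_j\asymp\kappa^{-1}(s-j/\kappa)^{-1}\e^{-\frac43(s-j/\kappa)^{3/2}},\qquad-\sqrt k\le j\le\kappa/\sqrt s.
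\]
By \eqref{eq:qneg}, the terms with $j<-\sqrt k$ add up to at most $C\e^{-ck^{1/6}}$. This is at most $C\kappa^{-1}s^{-3/2}\e^{-\frac43s^{3/2}}$, since $s^{3/2}\le k^{1/8}$. Summation gives \eqref{eq:psharp}, and \eqref{eq:qnear} follows.
\end{proof}

\section{Proofs of the hitting estimates}\label{sec:hit}

Throughout this section we discard the points outside $\N^2$, and $m_0$ is a large constant. Put $p_m=\e^{-m}/m$. We call a pair $(m,z)$ \emph{admissible} if $m\ge m_0$ and $k(z)\ge m^{10}$. In that case $s_0\le r_m\le k(z)^{1/15}$, and \eqref{eq:psharp} gives $p\asymp p_m$ at $s=r_m$.

We will also use the following observation. Among finitely many points with a given value of $k(z)$, at most two matter for the event $\cE_t$, because $G$ is increasing in both coordinates.

\subsection{The upper bound}

An \emph{$m$-block} is a down-right set on which $(m,z)$ is admissible, $\lfloor(m^2k(z))^{1/3}\rfloor$ is constant, and either $a\le b$ throughout or $a>b$ throughout.

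\begin{lm}\label{lm:block}
Let $\cD$ be an $m$-block on which $|s_t|\le r_m$.
\begin{enumerate}
\item[(a)] If $s_t\ge r_{m-1}$ on $\cD$, then $\PP(\cE_t(\cD))\le Cp_m$.
\item[(b)] If $s_t\ge-S$ on $\cD$ and $m$ is large enough, depending on $S$, then $\PP(\cE_t(\cD))\le1-c(S)$ for some $c(S)>0$.
\end{enumerate}
\end{lm}

\begin{proof}
Assume $a\le b$ on $\cD$. Fix $z_0=(k,b_0)\in\cD$, and put $\omega=(m^2k)^{-1/3}$. Every $z=(a,b)\in\cD$ has $|a/k-1|\le C\omega$. Moreover,
\[
|\sqrt a+\sqrt b-\sqrt t|\le r_m\sigma(z)/\sqrt{g(z)}\le Cr_mk^{-1/6}\le C\sqrt k\,\omega.
\]
Hence $|b/b_0-1|\le C\omega$ as well.

Let $z^*$ be $(1+1/m)z_0$ with both coordinates rounded up, and let $d=(d_1,d_2)=z^*-z$. Each coordinate of $d$ equals that of $z_0/m$ up to a factor $1+O(m\omega)$, and $m\omega\le m^{-3}$. So $d\in\N^2$, and
\[
\sigma(d)\asymp m^{-1/3}\sigma(z^*),\qquad\sigma(z)=(1+O(1/m))\sigma(z^*).
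\]
Furthermore,
\[
g(z^*)-g(z)-g(d)=\frac{2(\sqrt{ad_2}-\sqrt{bd_1})^2}{\sqrt{(a+d_1)(b+d_2)}+\sqrt{ab}+\sqrt{d_1d_2}}\le C\sqrt{kb_0}\,m\omega^2\le Cm^{-1/3}\sigma(z^*).
\]

On $\cE_t(\cD)$, let $z$ be the first point, in a fixed enumeration of $\cD$, with $G(z)>t$. Since $\cD$ is down-right, the rectangle from $z+(1,1)$ to $z^*$ is disjoint from all the rectangles defining $G$ on $\cD$. Its passage time is therefore independent of the choice of $z$, and is distributed as $G(d)$. Also, $G(z^*)$ is at least $G(z)$ plus this passage time. Let $r\in[-r_m,r_m]$ be a lower bound for $s_t$ on $\cD$, and note that $r_m/m\le m^{-1/3}$. For $T\ge1$ we obtain
\begin{equation}\label{eq:extend}
\PP(\cE_t(\cD))\inf_{d\in\N^2}\PP\big(G(d)\ge g(d)-T\sigma(d)\big)\le\PP\Big(G(z^*)>g(z^*)+(r-CTm^{-1/3})\sigma(z^*)\Big).
\end{equation}

For (a), use Lemma \ref{lm:tight}(a) to fix $T$ so that the infimum is at least $1/2$. With $r=r_{m-1}$ we have $\frac43(r-CTm^{-1/3})^{3/2}\ge m-C'$, and \eqref{eq:psharp} applies.

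For (b), choose $T$ so that the infimum is at least $1-c_{S+1}/2$, and then take $m$ so large that $CTm^{-1/3}\le1$. By Lemma \ref{lm:tight}(b), the right side of \eqref{eq:extend} with $r=-S$ is at most $1-c_{S+1}$.
\end{proof}

\begin{prop}\label{prop:upper}
If $W_t(\cD)\to0$, then $\PP(\cE_t(\cD))\to0$. If $W_t(\cD)$ is bounded, then $\limsup\PP(\cE_t(\cD))<1$.
\end{prop}

\begin{proof}
Suppose $W_t(\cD)\le S$. Then $s_t\ge-S$ on $\cD$, so $\cD$ is finite. Fix a large integer $M$, depending on $S$, with $r_M\ge S$. For $z\in\cD$, let $m(z)$ be the least $m\ge M$ with $s_t(z)\le r_m$. Split $\cD$ into four parts.
\begin{enumerate}
\item The points with $m(z)=M$ and $k(z)<M^{10}$. At most $2M^{10}$ of them matter. For large $t$, each has $\PP(G(z)\le t)\ge c(M)>0$, by Lemma \ref{lm:tight}(b).
\item The points with $m(z)=M$ and $k(z)\ge M^{10}$. They form at most $2N_M\le2S/p_M$ blocks, and Lemma \ref{lm:block}(b) applies to each.
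\item The points with $m(z)=m>M$ and $k(z)\ge m^{10}$. For each $m$ they form at most $2N_m$ blocks, each hit with probability at most $Cp_m\le1/2$. These probabilities add up to at most $CW_t(\cD)$.
\item The points with $m(z)>M$ and $k(z)<m(z)^{10}$. By \eqref{eq:pcrude}, this part is hit with probability at most
\[
\gamma(M)=C\sum_{k\ge1}\exp\big(-c(M\vee k^{1/10})^{1/3}\big),
\]
and $\gamma(M)\to0$ as $M\to\infty$.
\end{enumerate}
The events that a given set is not hit are decreasing in the weights. Harris' inequality therefore gives the second claim. If $W_t(\cD)\to0$, then for each fixed $M$ the first two parts are eventually empty. So $\limsup\PP(\cE_t(\cD))\le\gamma(M)$ for all large $M$, which gives the first claim.
\end{proof}

\subsection{The lower bound}

For an admissible pair $(m,z)$, let $X_{m,z}$ be the number of entries of $\Lambda(z)$ above $g(z)+r_m\sigma(z)$. Let $Q_{m,z}$ be the corresponding function $Q$, and let $u=(m^2k(z))^{1/3}$.

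\begin{lm}\label{lm:Q}
For admissible $(m,z)$ and $\delta\in[0,1]$,
\begin{equation}\label{eq:Q1}
Q_{m,z}(\delta)\le\frac{Cp_m}{(1+\delta u)^2}.
\end{equation}
For each fixed $\delta>0$,
\begin{equation}\label{eq:Q2}
Q_{m,z}(\delta)\le C(\delta)\,k(z)^{-1/2}p_m^2.
\end{equation}
\end{lm}

\begin{proof}
Put $s=r_m$ and $\theta=\delta\kappa/4$, so that $\delta u\asymp\theta s$. Let $\theta_0$ be twice the constant $C$ in the exponent of \eqref{eq:qfar}.

Suppose $\theta\le\theta_0$. Take $J=\lceil c's\kappa\rceil\le k$, with $c'$ small. By \eqref{eq:bessel} and \eqref{eq:qfar},
\[
Q(\delta)\le p\sum_{0\le j<J}q_j+p\,\e^{-\theta J/\kappa}\le Cp\big(\e^{-cs}+\e^{-c'\theta s}\big)\le\frac{Cp}{(1+\theta s)^2}.
\]
Suppose $\theta>\theta_0$. By \eqref{eq:bessel}, \eqref{eq:qnear} and \eqref{eq:qfar},
\[
Q(\delta)\le\sum_{i<0}\e^{-\theta|i|/\kappa}q_i\sum_{0\le j\le k}\e^{-\theta j/\kappa}q_j+p\,\e^{-\theta k/\kappa}\le\frac{C\sqrt s\,p}{\theta}\cdot\frac{\e^{-cs}}{\theta}+p\,\e^{-c\theta s}\le\frac{Cp}{(\theta s)^2}.
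\]
This proves \eqref{eq:Q1}.

For \eqref{eq:Q2}, split the sum at $j=\kappa/\sqrt s$ and use \eqref{eq:qnear}:
\[
Q(\delta)\le C(\delta)\,sp^2/\kappa^2+p\,\e^{-\delta\kappa/(4\sqrt s)}.
\]
Here $s/\kappa^2\le Ck^{-1/2}$ and $\kappa/\sqrt s\ge ck^{3/10}$, while $p\ge c\exp(-2k^{1/10})$.
\end{proof}

For each $m\ge m_0$, consider the points $z\in\cD$ with $s_t(z)\le r_m$ and $k(z)\ge m^{10}$. Choose one of them for each value of $\lfloor u\rfloor$ that occurs. Let $\cR$ be the set of chosen pairs $(m,z)$. It is finite, since $k$ is bounded on a down-right set. Put
\[
Z=\sum_{(m,z)\in\cR}X_{m,z}.
\]
Then $\{Z>0\}\subset\cE_t(\cD)$ and $\EE Z\asymp\sum_{\cR}p_m$.

At level $m\ge m_0$, the restriction $k\ge m^{10}$ removes at most $m^4$ values of $\lfloor u\rfloor$. For $m\le m_0$ we have $N_m\le2N_{m_0}$. Therefore
\begin{equation}\label{eq:mean}
\sum_mp_mN_m\le C(1+\EE Z),\qquad\text{and}\qquad\sum_mp_mN_m\le C\,\EE Z+o(1)\ \text{ if }\inf_{\cD}s_t\to\infty.
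\end{equation}

\begin{lm}\label{lm:var}
We have $\Var Z\le C\,\EE Z$.
\end{lm}

\begin{proof}
By Lemma \ref{lm:cov} and \eqref{eq:Q1}, two pairs $(m,z),(m',z')\in\cR$ satisfy
\[
|\Cov(X_{m,z},X_{m',z'})|\le\frac{C\sqrt{p_mp_{m'}}}{(1+\delta u)(1+\delta u')},\qquad\delta=\frac{|k-k'|}{k\vee k'}.
\]

First consider the pairs with $1/2\le k/k'\le2$. By symmetry assume $m\le m'$. The denominator is at least $c(1+m^{2/3}|k^{1/3}-k'^{1/3}|)^2$. For fixed $m'$, the numbers $k'^{1/3}$ lie in distinct cells of a grid of mesh $m'^{-2/3}$. So the sum over $(m',z')$ is at most
\[
C\sum_{m'\ge m}\sqrt{p_mp_{m'}}\,(m'/m)^{2/3}\le Cp_m.
\]

The remaining pairs have $\delta\ge1/2$. Their total contribution is at most
\[
C\Big(\sum_{\cR}\frac{\sqrt{p_m}}{u}\Big)^2\le C\sum_{\cR}p_m\cdot\sum_{m\ge1}\sum_{\ell\ge m^4}\ell^{-2}\le C\,\EE Z,
\]
because at level $m$ the integers $\lfloor u\rfloor$ are distinct and at least $m^4$.
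\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hit}]
By Lemma \ref{lm:var} and the second moment inequality,
\begin{equation}\label{eq:second}
\PP(\cE_t(\cD))\ge\frac{\EE Z}{C+\EE Z}.
\end{equation}
We may pass to subsequences freely.

Suppose $W_t(\cD)\to\infty$. Either $\inf_\cD s_t\to-\infty$, or $\EE Z\to\infty$ by \eqref{eq:mean}. Then $\PP(\cE_t(\cD))\to1$, by Lemma \ref{lm:tight}(a) in the first case and by \eqref{eq:second} in the second.

Suppose $W_t(\cD)$ is bounded away from $0$. If $\inf_\cD s_t$ is bounded above, then $\PP(\cE_t(\cD))$ is bounded away from $0$ by Lemma \ref{lm:tight}(b). If $\inf_\cD s_t\to\infty$, the same follows from \eqref{eq:mean} and \eqref{eq:second}.

Together with Proposition \ref{prop:upper}, these statements give both equivalences.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mix}}

By transposition, assume that $\cD'$ has the larger values of $a-b$. Suppose that, along a subsequence, $\PP(\cE_t(\cD))$ and $\PP(\cE_t(\cD')^c)$ are bounded away from $0$. We show that, along a further subsequence, so is $\PP(\cE_t(\cD)\setminus\cE_t(\cD'))$.

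Points with $g\le t-t^{3/4}$ have $s_t\ge ct^{1/4}$ and $k\le t$. By \eqref{eq:pcrude}, we may delete them from both sets at a cost $o(1)$ in probability. A point with $g\ge t+t^{3/4}$ is hit with probability tending to $1$. Such a point cannot lie in $\cD'$, and if one lies in $\cD$ we are done. We are also done if $\cD'$ is empty. So assume that $\cD'$ is nonempty and that $g=(1+o(1))t$ uniformly on both sets.

We have $2\sqrt a=\sqrt g+(a-b)/\sqrt g$ and $2\sqrt b=\sqrt g-(a-b)/\sqrt g$. Hence all $z\in\cD$ and $z'\in\cD'$ satisfy
\begin{equation}\label{eq:sep}
\sqrt{a'}-\sqrt a\ge\eps\sqrt t/3,\qquad\sqrt b-\sqrt{b'}\ge\eps\sqrt t/3,\qquad\delta(z,z')\ge\eps/4.
\end{equation}
So one down-right path passes through $\cD$ and then through $\cD'$. Let $z'$ be the first point of $\cD'$, and let $H=\cE_t(\cD')^c$. By the Markov property, every square integrable function $Y$ of the shapes on $\cD$ satisfies
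\begin{equation}\label{eq:markov}
|\Cov(Y,\mathbf 1_H)|\le\Var\big(\EE[Y\mid\Lambda(z')]\big)^{1/2}.
\end{equation}
After passing to a subsequence, one of the following cases holds.

\emph{Case 1: some $z\in\cD$ has $s_t(z)$ bounded above and $k(z)$ bounded.} By \eqref{eq:sep}, $a$ is bounded and $a/a'\to0$. By \eqref{eq:w}, $w_\lambda^2\le a/a'$ for every nonempty $\lambda$. Take $Y=\mathbf 1\{G(z)>t\}$. The right side of \eqref{eq:markov} tends to $0$, while $\EE Y$ is bounded away from $0$ by Lemma \ref{lm:tight}(b). The claim follows.

\emph{Case 2: some $z\in\cD$ has $s_t(z)$ bounded above and $k(z)\to\infty$.} Take $Y=X_{m,z}$, with a fixed $m\ge m_0$ such that $r_m\ge s_t(z)$.

\emph{Case 3: $\inf_\cD s_t\to\infty$.} Take $Y=Z$. Its mean is bounded away from $0$, by Theorem \ref{thm:hit} and \eqref{eq:mean}. All pairs in $\cR$ have $m\to\infty$, and hence $k\to\infty$.

In Cases 2 and 3 we have $\{Y>0\}\subset\cE_t(\cD)$ and $\EE Y^2=O((\EE Y)^2)$, by \eqref{eq:Q1} and Lemma \ref{lm:var}. By Lemma \ref{lm:cov}, \eqref{eq:Q2} and the triangle inequality in $L^2$, the right side of \eqref{eq:markov} is $o(\EE Y)$. Therefore, eventually,
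\[
\PP(Y>0,\,H)\ge\frac{(\EE[Y\mathbf 1_H])^2}{\EE Y^2}\ge\frac{\PP(H)^2(\EE Y)^2}{4\,\EE Y^2},
\]
which is bounded away from $0$. \qed

\section{From last passage percolation to TASEP}\label{sec:tasep}

\subsection{The envelope formula}

Construct all processes from the same Poisson clocks, independent of $\eta$. When the clock of the bond $(x,x+1)$ rings, the height $h_t(x)$ is replaced by $\min(h_t(x-1),h_t(x+1)+1)$. Let $\xi^y_t$ be the process started from $\mathbf 1_{(-\infty,y]}$, and let $H_t^y(x)=\xi_t^y((x,\infty))$ be its height function. The configuration $\xi^y_t$ is increasing in $y$. Since the update commutes with minima, we have the envelope formula \cite{Sep99}
\begin{equation}\label{eq:env}
h_t(x)=\min_{y\in\Z}\{h(y)+H_t^y(x)\}.
\end{equation}
For $A\subset\Z$, put $M_t(A)=\min_{y\in A}\{h(y)+H_t^y(0)\}$, with $M_t(\emptyset)=\infty$.

\begin{lm}\label{lm:reverse}
For fixed $\eta$, disjoint $A,A'\subset\Z$ and $n,n'\in\Z$, the pair of events $\{M_t(A)<n\}$, $\{M_t(A')<n'\}$ has the same joint law as the pair $\cE_t(\cD_n(A))$, $\cE_t(\cD_{n'}(A'))$.
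\end{lm}

\begin{proof}
By inclusion--exclusion and monotone limits, it suffices to show that, for finitely many sites $y$ and integers $a_y$,
\[
\PP(H_t^y(0)\ge a_y\text{ for all }y)=\PP(G(a_y,a_y-y)\le t\text{ for all }y).
\]
The event on the left is $\{h'_t(0)\ge0\}$, where $h'_0(x)=\min_y\{(y-x)_+-a_y\}$. Let $\tau(x,\ell)$ be the first time at which $h'_t(x)\ge\ell$. It vanishes if $\ell\le h_0'(x)$. Otherwise it equals $\max(\tau(x-1,\ell),\tau(x+1,\ell-1))$ plus an independent exponential variable.

Use the coordinates $(i,j)=(1-\ell,1-\ell-x)$. The point $(x,\ell)=(0,0)$ becomes $(1,1)$, and the two predecessors of $(i,j)$ are $(i,j+1)$ and $(i+1,j)$. The condition $\ell>h_0'(x)$ says that $i\le a_y$ and $j\le a_y-y$ for some $y$. Hence $\tau(0,0)$ is distributed as $\max_yG(a_y,a_y-y)$.
\end{proof}

\subsection{Minimizers and the local law}

Suppose $h(y)+H_t^y(x)\le h_t(x)+K$. Applying \eqref{eq:env} at $x\pm L$ gives
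\begin{equation}\label{eq:compare}
\eta_t((x-L,x])\le\xi_t^y((x-L,x])+K,\qquad\eta_t((x,x+L])\ge\xi_t^y((x,x+L])-K.
\end{equation}
For $0<\theta<1$, let $\xi_t^{[\theta]}=\xi_t^{\lfloor(2\theta-1)t\rfloor}$. By Rost's theorem \cite{Ros81}, its law converges to $\nu_\theta$. Put $\xi_t^{[\theta]}\equiv0$ for $\theta\le0$ and $\xi_t^{[\theta]}\equiv1$ for $\theta\ge1$. Then $\xi_t^y\le\xi_t^{[\theta]}$ if $\theta>0$ and $\rho_t(y)\le\theta$. Similarly, $\xi_t^y\ge\xi_t^{[\theta]}$ if $\theta<1$ and $\rho_t(y)\ge\theta$.

\begin{lm}\label{lm:local}
Let $\eta$ have law $\mu$.
\begin{enumerate}
\item[(a)] $\mu S(t)\to\nu_\rho$ if and only if $\PP\big(M_t(A_t(\rho,\eps)^c)\le h_t(0)+K\big)\to0$ for all $\eps,K>0$.
\item[(b)] $\mu S(t)\to\delta_\zeta$ if and only if $\PP\big(M_t(A_t(0,\eps))=M_t(A_t(1,\eps))=h_t(0)\big)\to1$ for all $\eps>0$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) Suppose $\mu S(t)\to\nu_\rho$. If some $y$ with $\rho_t(y)\le\rho-\eps$ is within $K$ of the minimum at $0$, then \eqref{eq:compare} gives
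\[
\eta_t((-L,0])\le\xi_t^{[\rho-\eps/2]}((-L,0])+K.
\]
As $t\to\infty$, the two counts converge in law to binomial variables with means $\rho L$ and $(\rho-\eps/2)L$. Letting $L\to\infty$ shows that the probability of this event tends to $0$. The sites with $\rho_t(y)\ge\rho+\eps$ are handled by the second inequality in \eqref{eq:compare}.

Conversely, the function $x\mapsto h(y)+H_t^y(x)-h_t(x)$ is $1$-Lipschitz. So on the event $M_t(A_t(\rho,\eps)^c)>h_t(0)+L$, all minimizers in \eqref{eq:env} for $|x|\le L$ lie in $A_t(\rho,\eps)$. Apply \eqref{eq:compare} with $K=0$ to intervals of length one. This gives $\xi_t^{[\rho-\eps]}\le\eta_t\le\xi_t^{[\rho+\eps]}$ on $(-L,L]$. Let $t\to\infty$ and then $\eps\to0$.

(b) Suppose both sets contain a minimizer at $0$. Then \eqref{eq:compare} gives $\eta_t((-L,0])\le\xi_t^{[\eps]}((-L,0])$ and $\eta_t((0,L])\ge\xi_t^{[1-\eps]}((0,L])$. Letting $t\to\infty$ and then $\eps\to0$ proves sufficiency.

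Conversely, let $\eps<1$, suppose $\eta_t((-L,0])=0$, and let $y$ be a minimizer at $-L$. Then
\[
h_t(0)\le h(y)+H_t^y(0)\le h(y)+H_t^y(-L)=h_t(-L)=h_t(0).
\]
So $y$ is also a minimizer at $0$, and $\xi_t^y((-L,0])=0$. If $\rho_t(y)\ge\eps$, this forces $\xi_t^{[\eps]}((-L,0])=0$, an event of limiting probability $(1-\eps)^L$. Let $L\to\infty$. The argument for $A_t(1,\eps)$ is symmetric, using $\eta_t((0,L])=L$ and a minimizer at $L$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Condition on $\eta$. The limits in Lemma \ref{lm:local} hold if and only if the conditional probabilities converge in $\mu$-probability. Let $f_t(\eta)$ and $f'_t(\eta)$ be nonnegative functions. Suppose that $f_t(\eta)\to0$ implies $f'_t(\eta)\to0$ along every sequence of pairs $(t,\eta)$ with $t\to\infty$. Then the same implication holds for convergence in $\mu$-probability. We may therefore argue along such sequences, with $\eta$ deterministic.

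\medskip
\noindent\emph{Part (a).} Write $A=A_t(\rho,\eps)$ and $K=\lceil1/\eps\rceil$. By Lemma \ref{lm:reverse} and Theorem \ref{thm:hit}, the infimum in \eqref{eq:testa} tends to $0$ if and only if there are integers $n$, varying along the sequence, such that
\begin{equation}\label{eq:level}
\PP(M_t(A)<n)\to1,\qquad\PP(M_t(A^c)<n+K)\to0.
\end{equation}
This implies $\PP(M_t(A^c)\le h_t(0)+1/\eps)\to0$. Since $\eps$ is arbitrary, Lemma \ref{lm:local}(a) gives sufficiency.

For necessity, put $A'=A_t(\rho,\eps/2)$. By Lemma \ref{lm:local}(a), we may assume that $\PP(M_t(A'^c)\le h_t(0)+K)\to0$. Split $A^c$ into $B^-=\{\rho_t\le\rho-\eps\}$ and $B^+=\{\rho_t\ge\rho+\eps\}$. Then
\[
\PP\big(M_t(B^\pm)\le M_t(A')+K\big)\to0.
\]
Fix $\gamma\in(0,1)$, and let $n$ be the least integer with $\PP(M_t(A')<n)\ge1-\gamma$. Then $\PP(M_t(A')\ge n-1)>\gamma$, whereas
\[
\PP\big(M_t(B^\pm)<n+K,\ M_t(A')\ge n-1\big)\to0.
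\]
The sets $B^\pm$ are at distance at least $\eps t$ from $A'$, and the two coordinates of $z_n(y)$ differ by $y$. So Lemma \ref{lm:reverse} and Proposition \ref{prop:mix} give $\PP(M_t(B^\pm)<n+K)\to0$. Letting $\gamma\to0$ sufficiently slowly along the sequence proves \eqref{eq:level}.

\medskip
\noindent\emph{Part (b).} Write $M^0=M_t(A_t(0,\eps))$ and $M^1=M_t(A_t(1,\eps))$. As before, the infimum in \eqref{eq:testb} tends to $0$ if and only if there are integers $n$ such that
\begin{equation}\label{eq:levelb}
\PP(M^0=M^1=h_t(0)=n)\to1.
\end{equation}
Lemma \ref{lm:local}(b) gives sufficiency.

For necessity, we may assume that $\eps<1/4$ and that $\PP(M^0=M^1=h_t(0))\to1$. The two sets of sites are at distance at least $t$. Lemma \ref{lm:reverse} and Proposition \ref{prop:mix} show that $\PP(M^1<n')\,\PP(M^0\ge n')\to0$ for any sequence of integers $n'$. Hence
\[
\PP(h_t(0)<n')\,\PP(h_t(0)\ge n')\to0.
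\]
Let $n$ be a median of $h_t(0)$. Taking $n'=n$ and $n'=n+1$ gives \eqref{eq:levelb}. \qed

\section{Application to the standing shock}\label{sec:shock}

In this section, constants may depend on $\rho$. We write $A=A_t(\rho,\eps)$, $K=\lceil1/\eps\rceil$ and $\bar n=n-\rho(1-\rho)t$.

\subsection{Evaluating the series}

For $|y|\le t$, direct computation gives
\[
z_n(y)+(\Gamma,\Gamma)=\Big(\frac{(t+y)^2}{4t},\frac{(t-y)^2}{4t}\Big),\qquad\Gamma=\Gamma_n(y)=D(y)+\frac{(|y|-vt)^2}{4t}-\bar n.
\]
At this shifted point, $g=t$. Put $\gamma=\frac12\min(v,1-v)$ and $Y^\pm=\{y:|y\mp vt|\le\gamma t\}$.

The slope of $g$ in the direction $(1,1)$ is at least $4$. When both coordinates are of order $t$, this slope is bounded and $\sigma\asymp t^{1/3}$. Also, $\sigma\le C\sqrt g$ on $\N^2$. Writing $s=s_t(z_n(y))$, we obtain the following facts for large $t$.
\begin{enumerate}
\item[(i)] If $y\in Y^\pm$ and $|\Gamma|\le ct$, with $c$ small, then $k(z_n(y))\asymp t$, $s$ has the sign of $\Gamma$, and $|s|\asymp|\Gamma|t^{-1/3}$. If $y\in Y^\pm$ and $\Gamma\le-ct$, then $s\le-c'\sqrt t$.
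\item[(ii)] If $|y|\le t$ and $\Gamma\ge ct$, for any fixed $c>0$, then $z_n(y)\notin\N^2$ or $s\ge c'\sqrt t$. If $\Gamma_n(\pm\lfloor t\rfloor)\ge1$, then $z_n(y)\notin\N^2$ for $\pm y>t$.
\end{enumerate}

\begin{lm}\label{lm:count}
Let $t\to\infty$.
\begin{enumerate}
\item[(a)] If every $y\in B$ has $z_n(y)\notin\N^2$ or $s\ge(\log t)^{2/3}$, then $W_t(B,n)\to0$.
\item[(b)] Let $B\subset Y^-\cup Y^+$, and let $F$ consist of one or two real numbers. Suppose that on $B$,
\[
\Gamma_n(y)\ge\frac{\dist(y,F)^2}{4t}+\vartheta t^{1/3}.
\]
Then $W_t(B,n)$ is bounded if $\vartheta$ is bounded below, and it tends to $0$ if $\vartheta\to\infty$.
\end{enumerate}
\end{lm}

\begin{proof}
In both cases $k\le t$, so $N_m\le(m^2t)^{1/3}$. In (a), $N_m=0$ for $m<\frac43\log t$, and the claim follows.

In (b), $s$ is bounded below by (i) and (ii). Suppose $r_m\le t^{1/4}$. Then $s\le r_m$ forces $|\Gamma|\le Cm^{2/3}t^{1/3}$ and $\dist(y,F)\le Cm^{1/3}t^{2/3}$. So $k=(t-|y|)^2/(4t)-\Gamma\asymp t$ lies in at most two intervals of length $Cm^{2/3}t^{2/3}$. This gives $N_m\le Cm^{4/3}$. If $r_m>t^{1/4}$, then $N_m\le(m^2t)^{1/3}\le m^2$. Finally, if $\vartheta\to\infty$, then $\inf s\to\infty$, and dominated convergence applies.
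\end{proof}

We record one consequence. Suppose that $D(y)\ge-o(t)$ uniformly for $|y|\le t$, and that $\bar n=o(t)$. A site of $A^c\setminus Y^+$ with $|y|\le t$ has $\big||y|-vt\big|\ge\min(\gamma,2\eps)t$. So (ii) and Lemma \ref{lm:count}(a) give
\begin{equation}\label{eq:remote}
W_t(A^c\setminus Y^+,n+K)\to0.
\end{equation}

\subsection{Proof of Corollary \ref{cor:regular}}

Suppose $D(L)/L^{1/3}\to\infty$, and fix $\eps>0$. Choose $n$ so that $\bar n=o(t)$, $\bar n/t^{1/3}\to\infty$ and $(\min_{Y^+}D-\bar n)/t^{1/3}\to\infty$. At $y=-\lfloor vt\rfloor\in A$ we have $\Gamma_n(y)/t^{1/3}\to-\infty$. So $W_t(A,n)\to\infty$ by (i). Lemma \ref{lm:count}(b) with $F=\{vt\}$, together with \eqref{eq:remote}, gives $W_t(A^c,n+K)\to0$. Thus \eqref{eq:testa} holds.

Conversely, suppose $D(L)\le CL^{1/3}$ along a sequence $L\to\infty$. Take $t=L/v$ and $\eps=\gamma/4$, so that $A\subset Y^-$. If $\bar n\ge0$, then $\Gamma_{n+K}(L)\le Ct^{1/3}$, and $W_t(A^c,n+K)\ge c$ by (i). If $\bar n\le0$, then $W_t(A,n)\le C$ by Lemma \ref{lm:count}(b) with $F=\{-vt\}$. So \eqref{eq:testa} fails. \qed

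\subsection{Proof of Corollary \ref{cor:log}}

(a) Since $D(y)=o(|y|)$, we have $U^-=o(t)$, and this minimum is attained at some $L=vt+o(t)$. Choose $n$ with $\bar n=U^-+t^{1/3}(\log t)^{1/3}+O(1)$. The site $-L$ gives $W_t(A,n)\to\infty$. On $Y^+$ we have $\Gamma_{n+K}\ge\frac12C_1t^{1/3}(\log t)^{2/3}$. If $C_1$ is large, Lemma \ref{lm:count}(a) applies on $Y^+$. With \eqref{eq:remote}, this proves \eqref{eq:testa}.

\medskip
(b) Let $t_i=2^i$ and $w_i=t_i^{3/4}$. For $i\ge i_0$, with $i_0$ large, the windows $I_i=(vt_i-w_i,vt_i+w_i)$ are disjoint. Define
\[
E(L)=\sum_{i\ge i_0}\frac{\big(w_i^2-(L-vt_i)^2\big)_+}{4t_i}.
\]
The slope of $E$ tends to $0$. So, for a small constant $\theta>0$, there is a configuration with
\[
D(-L)=2E(L)+O(1),\qquad D(L)=E(L)+\theta L^{1/3}(\log L)^{2/3}+O(1).
\]

\emph{The Hopf--Lax gap.} Let $d$ be the distance from $vt$ to the complement of the windows. Choosing $L$ next to the nearest point of that complement gives $U^-(t)\le d^2/(4t)+O(1)$. We claim that, for all $L$,
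\[
E(L)+\frac{(L-vt)^2}{4t}\ge\frac{d^2}{4t}-O(t^{1/4}).
\]
This is clear unless $vt$ and $L$ lie in the same window $I_i$. In that case, replacing the denominator $4t_i$ of $E$ by $4t$ costs $O(w_i^3/t^2)=O(t^{1/4})$. It makes the left side linear in $L$, so the minimum is at an endpoint of $I_i$, and the claim follows. The minimum defining $U^+$ is attained at some $L\ge vt/2$. Hence $U^+-U^-\ge c\theta t^{1/3}(\log t)^{2/3}$ for all large $t$.

\emph{Failure of the test.} Take $t=t_i$, $w=w_i$ and $\eps=\gamma/4$. If $\bar n\le w^2/(4t)$, then on $A\subset Y^-$,
\[
\Gamma_n(y)\ge\frac{|w^2-(y+vt)^2|}{4t}-O(1)\ge\frac{\dist(y,\{-vt\pm w\})^2}{4t}-O(1).
\]
So $W_t(A,n)\le C$ by Lemma \ref{lm:count}(b).

If $\bar n>w^2/(4t)$, then $\Gamma_{n+K}\le C\theta t^{1/3}(\log t)^{2/3}$ on all of $I_i$. Let $m=\lceil(\log t)/24\rceil$. For $\theta$ small, (i) gives $s\le r_m$ on $I_i$. If $s\le-1$ somewhere on $I_i$, then $W_t(A^c,n+K)\ge1$. Otherwise $k\le t$ on $I_i$. There $k=n+K-h(y)-y$ decreases by one at each empty site, so it takes at least $\rho w$ consecutive values. Hence $N_m\ge cwt^{-2/3}=ct^{1/12}$, and
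\[
W_t(A^c,n+K)\ge ct^{1/12}\e^{-m}/m\to\infty.
\]
In all cases the expression in \eqref{eq:testa} stays bounded away from $0$, uniformly in $n$. By Theorem \ref{thm:main}, $\delta_\eta S(t)$ does not converge to $\nu_\rho$. \qed

\end{document}
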